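\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cr}{C^\ast_r}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Non-isomorphism of reduced Artin group $C^\ast$-algebras]{Non-isomorphism of reduced right-angled Artin group $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if no star of a finite graph is contained in another, then the reduced $C^\ast$-algebra of its right-angled Artin group determines the graph among all finite graphs. This classifies the reduced $C^\ast$-algebras of graph products of non-abelian free groups, which neither K-theory nor the group factor can do. The result follows from a rigidity theorem for graph products of torsion-free hyperbolic groups over arbitrary finite graphs, which recovers the $C^\ast$-algebras of certain subgroups up to stable isomorphism.
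\end{abstract}
\maketitle

\section{Introduction}

Since the 1982 theorem of Pimsner and Voiculescu \cite{PV}, it has been known that $\Cr(\F_n)$ determines $n$. Gao and Kunnawalkam Elayavalli \cite{GKE} recently gave another proof, in which K-theory is replaced by a space of embeddings into a II$_1$ factor. One would like to know whether mixing $C^\ast$-algebras and II$_1$ factors can also separate algebras that K-theory cannot. The question has become more pressing now that the free group factors are known to be isomorphic \cite{OAI}, as are many reduced free products with the same K-theory \cite{Shl, ELN, CHS}; see also the closing discussion in \cite{KE}.

We answer it for right-angled Artin groups. Such a group has one generator for each vertex of a finite graph, and two generators commute when the vertices are adjacent. We prove that \emph{if no two distinct vertices of $\Gamma$ satisfy $\st(v)\subset\st(w)$, and $\Gamma'$ is any finite graph whose right-angled Artin group has the same reduced $C^\ast$-algebra as that of $\Gamma$, then $\Gamma'\cong\Gamma$} (Corollary \ref{col: raag}). Here $\st(v)$ consists of $v$ and its neighbors. The hypothesis holds for all graph products of non-abelian free groups of finite rank, in particular for their direct products, and for all triangle-free graphs without leaves. By contrast, K-theory records only the numbers of even and of odd cliques. For example, the groups
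\[
(\F_2\times\F_6)\ast\F_2\qquad\text{and}\qquad(\F_3\times\F_4)\ast\F_3
\]
have isomorphic factors by \cite{OAI}. Their reduced $C^\ast$-algebras are simple, exact and monotracial, have strict comparison \cite{AGKEP}, and have the same Elliott invariant, with $K_0=\Z^{13}$ and $K_1=\Z^{10}$. We show that they are not isomorphic. The underlying result is Theorem \ref{thm: main}, which applies to graph products of torsion-free hyperbolic groups with no condition on the graphs. It includes a $C^\ast$-algebraic form of the unique prime factorization theorem of Ozawa and Popa \cite{OP} (Corollary \ref{col: vertex}).

The closest earlier results concern von Neumann algebras of graph products \cite{CDD, BCC, DV, HI}. In particular, Horbez and Ioana \cite{HI} distinguish right-angled Artin groups over graphs in which no link of a vertex lies in the star of another. By \cite{OAI}, no argument at that level can recover the rank of a free vertex group. We work instead with the $C^\ast$-algebra generated by the left and right regular representations, first studied for $\F_2$ by Akemann and Ostrand \cite{AO}. Spectral gap puts the Jones projections of certain subgroups in this algebra. A homotopy argument shows that the ideals they generate do not depend on the presentation as a group algebra, and we extract the $C^\ast$-algebras of the subgroups from the subquotients. We borrow Ozawa's use of bi-exactness and of exactness to pass to a weak closure \cite{Oza, BO}, as well as Popa's intertwining technique \cite{Popa}. Relative bi-exactness of graph products is also studied in \cite{Oya}. The last step uses the known K-theory of the subgroups, so we do not reprove \cite{PV}. Nor do we classify all right-angled Artin group $C^\ast$-algebras: our method does not separate $\Z\ast\Z\ast\Z^3$ from $\Z^2\ast\Z^2\ast\Z^2$, and \cite{ELN} suggests that nothing does.

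\section{Proof of main result}

Ideals are closed and two-sided, and $\otimes$ is the minimal tensor product. Let $\Gamma$ be a finite simple graph with vertex set $V$. Write $\lk(v)$ for the set of neighbors of $v$, and $\st(v)=\lk(v)\cup\{v\}$. Let $(G_v)_{v\in V}$ be non-trivial torsion-free hyperbolic groups and let $G$ be their graph product, that is, their free product modulo the relations $[G_v,G_w]=1$ for adjacent $v,w$. Right-angled Artin groups are the case $G_v=\Z$. For $S\subset V$, the subgroup $G_S$ generated by the $G_v$, $v\in S$, is the graph product over the induced subgraph. Killing the other vertex groups gives a retraction $r_S:G\to G_S$, and $G_S\cap G_T=G_{S\cap T}$.

\begin{defn}
For $S\subset V$, let $S^\perp=\bigcap_{v\in S}\lk(v)$, with $\emptyset^\perp=V$, and
\[
Z(S)=\{v\in S: G_v\cong\Z,\ S\subset\st(v)\},\qquad S_0=S\setminus Z(S),\qquad C(S)=Z(S)\cup S^\perp.
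\]
We call $S$ \emph{centerless} if $Z(S)=\emptyset$, and we put
\[
\cS=\{L^\perp: L\subset V\text{ is centerless}\}.
\]
A set is \emph{basic} if it consists of one vertex with non-cyclic group, or of two non-adjacent vertices.
\end{defn}

The centerless sets are exactly the unions of basic sets, and $S_0$ is the largest centerless subset of $S$. Hence $\cS$ contains $V$ and is closed under intersections. If $S=L^\perp$ with $L$ centerless, then $S^{\perp\perp}=S$, and $S^\perp$ is centerless. Indeed, $L\subset S^\perp$, so a vertex of $Z(S^\perp)$ would lie outside $L$ and be adjacent to all of $L$, whereas $S\cap S^\perp=\emptyset$. Note also that $G_S$ and $G_T$ commute if and only if $T\subset C(S)$.

Put $B_S=\Cr(G_{S_0})$, so that
\begin{equation}\label{eq: center}
\Cr(G_S)=C(\T^{Z(S)})\otimes B_S.
\end{equation}
The group $G_{S_0}$ is a direct product of torsion-free acylindrically hyperbolic groups \cite[Corollary 2.13]{MO}, so $B_S$ is simple and has a unique trace \cite[Theorem 2.35]{DGO}. It is also exact, since graph products are built from the vertex groups by direct products and amalgams \cite{Dyk}.

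We use Green's normal form \cite{Gre}. Each $g\in G$ is a product $x_1\cdots x_n$ of \emph{syllables} $x_i\in G_{v_i}\setminus\{1\}$, and $v_i$ is the \emph{type} of the position $i$. The word is \emph{reduced} if any two syllables of the same type $v$ are separated by one whose type is not in $\st(v)$. The reduced words for $g$ are the shortest ones, and they differ by swaps of consecutive syllables of adjacent types. The set of types that occur is $\supp(g)$. Let $\preceq$ be the partial order on positions generated by declaring $i\preceq j$ when $i\le j$ and $v_i,v_j$ are not adjacent. Positions of the same type are comparable, incomparable positions have adjacent types, and the reduced words for $g$ correspond to the linear extensions of $\preceq$.

We start with a standard fact about double cosets.

\begin{lem}\label{lem: cosets}
If $g$ has the fewest syllables among the elements of $G_SgG_T$, then $G_S\cap gG_Tg^{-1}=G_U$, where $U=S\cap T\cap\supp(g)^\perp$.
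\end{lem}

\begin{proof}
No reduced word for $g$ begins with a type in $S$ or ends with a type in $T$. So if $xg=gy$ with $x\in G_S\setminus\{1\}$ and $y\in G_T$, both concatenations are reduced. The first syllable $a$ of $x$ has type in $S$ and is $\preceq$-minimal in $gy$. It therefore lies in $y$, and its type is adjacent to all of $\supp(g)$. Thus $a\in G_U$ and $(a^{-1}x)g=g(a^{-1}y)$. By induction $x\in G_U$. The reverse inclusion is clear.
\end{proof}

\begin{defn}
On $\ell^2G$, let $\lambda(g)\delta_x=\delta_{gx}$ and $\rho(g)\delta_x=\delta_{xg^{-1}}$, and let $D$ be the $C^\ast$-algebra generated by $\lambda(G)$ and $\rho(G)$. Write $1_Y$ for the projection onto $\ell^2Y$, and $e_S=1_{G_S}$.
\end{defn}

\begin{lem}\label{lem: gap}
We have $e_S\in D$ for every $S\in\cS$.
\end{lem}

\begin{proof}
Since $e_Se_T=e_{S\cap T}$, we may assume $S=L^\perp$ with $L$ basic. Then $G_L$ is torsion-free hyperbolic, so its non-trivial elements have cyclic centralizers. If $L$ is a single vertex, let $F=G_L$. Otherwise let $F\cong\F_2$ be generated by one non-trivial element from each of the two vertex groups. In both cases $F$ is finitely generated and non-amenable.

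We claim that the centralizer in $F$ of any $g\notin G_S$ is cyclic. Write $g=ag_0c$ with $a,c\in G_L$ and $g_0$ shortest in $G_LgG_L$. By Lemma \ref{lem: cosets}, the centralizer lies in $aG_Ua^{-1}$, where $U=L\cap\supp(g_0)^\perp$. If $U\neq L$, then $r_U$ embeds it in the cyclic group $r_U(F)$. If $U=L$, then $g_0\in G_S$ and $g=acg_0$, so it is the centralizer of $ac\neq1$. This proves the claim.

It follows that the conjugation representation of $F$ on $\ell^2(G\setminus G_S)$ is weakly contained in the regular one. Let $h$ be the average of $\lambda(s)\rho(s)$ over a finite symmetric generating set of $F$. It is the identity on $\ell^2G_S$, and by Kesten's theorem it has norm less than $1$ on the complement. Hence $h^n\to e_S$ in norm.
\end{proof}

\begin{lem}\label{lem: corner}
Let $S,T\in\cS$ and $g\in G$. There are $a\in G_S$, $c\in G_T$ and $U\in\cS$ with $U\subset S\cap T$ such that, for every $h\in G$, the operator $e_S\lambda(g)\rho(h)e_T$ is either zero or of the form
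\[
\lambda(a)\rho(b)\,e_U\,\lambda(c)\rho(d),\qquad b\in G_S,\ d\in G_T.
\]
\end{lem}

\begin{proof}
Write $g=ag_0c$ with $g_0$ shortest in $G_SgG_T$, and put $U=S\cap T\cap\supp(g_0)^\perp$. If the operator is non-zero, then $h=bg_0d$ for some $b\in G_S$, $d\in G_T$. By Lemma \ref{lem: cosets}, and since $g_0$ commutes with $G_U$, we have $e_S\lambda(g_0)\rho(g_0)e_T=e_U$. This gives the formula.

Now $U=L^\perp$ for $L=S^\perp\cup T^\perp\cup\supp(g_0)$. Suppose $z\in Z(L)$. As $S^\perp$ and $T^\perp$ are centerless, $z$ lies in neither, so $z\in\supp(g_0)$ and $z\in S^{\perp\perp}=S$. Since $\supp(g_0)\subset\st(z)$, some reduced word for $g_0$ begins with type $z$, contradicting minimality. So $U\in\cS$.
\end{proof}

For $S\in\cS$, let $I_S$ be the ideal of $D$ generated by $e_S$, and put
\[
I^S=\sum_{T\in\cS,\ T\not\supset S}I_T,\qquad Q_S=e_SDe_S/e_SI^Se_S.
\]
Fix a product $g_S$ of one non-trivial element from each $G_v$, $v\in S$. If $T\not\supset S$ and $c,d\in G$, then applying $r_{\{v\}}$ for some $v\in S\setminus T$ shows that
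\begin{equation}\label{eq: escape}
\text{the sets }g_S^n\,cG_Td,\quad n\in\Z,\quad\text{are pairwise disjoint.}
\end{equation}

\begin{lem}\label{lem: averaging}
Let $S\in\cS$ and let $I$ be an ideal of $D$. If $e_S\in I+I^S$, then $e_S\in I$. In particular $e_S\notin I^S$.
\end{lem}

\begin{proof}
The unital completely positive maps $\Phi_N(x)=\frac1N\sum_{n=1}^N\lambda(g_S^n)x\lambda(g_S^{-n})$ fix $e_S$ and preserve $I$. The ideal $I^S$ is the closed span of the elements $x=\lambda(g)\rho(h)1_{cG_Td}$ with $T\in\cS$, $T\not\supset S$. For these, \eqref{eq: escape} gives $\|\Phi_N(x)\|^2\le\|\Phi_N(x^\ast x)\|=1/N$. So $\Phi_N\to0$ pointwise on $I^S$, and the lemma follows.
\end{proof}

To compute $Q_S$ we need a relative form of bi-exactness. Call a subset of $G$ \emph{small} if it is a finite union of sets $cG_{L^\perp}d$ with $c,d\in G$ and $L$ basic.

\begin{lem}\label{lem: biexact}
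For every finite $E\subset G$ and $\varepsilon>0$, there are a map $\mu:G\to\Prob(G)$ and a small set $Y$ such that $\|\mu(agb)-a\mu(g)\|_1<\varepsilon$ for all $a,b\in E$ and $g\notin Y$.
\end{lem}

\begin{proof}
Fix a finite symmetric generating set of each $G_v$, equal to $\{\pm1\}$ if $G_v=\Z$, and let $|\cdot|$ be the word length. Hyperbolic groups are bi-exact \cite[Sections 5.3 and 15.1]{BO}. This gives maps $\nu_v:G_v\to\Prob(G_v)$ such that
\[
\eta(r):=\sup\{\|\nu_v(axb)-a\nu_v(x)\|_1: v\in V,\ a,b,x\in G_v,\ |a|,|b|\le1,\ |x|\ge r\}
\]
tends to $0$ as $r\to\infty$. Translates of small sets are small, so it suffices to treat multiplication on one side by one generator.

Fix $k\ge1$ and let $s,t\in\{k+1,\dots,2k\}^V$. Given a reduced word $g=x_1\cdots x_n$, put
\[
d_v(i)=\sum_{j\preceq i,\ v_j=v}|x_j|,\qquad d^v(i)=\sum_{j\succeq i,\ v_j=v}|x_j|,
\]
\[
\mathsf P=\{i: d_v(i)\le t_v\text{ for all }v\},\qquad \mathsf R=\{i: d^v(i)\le s_v\text{ for all }v\}.
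\]
The set $\mathsf P$ is downward closed and $\mathsf R$ is upward closed. In each of them the syllables have total length at most $2k|V|$. Let $\mathsf Q$ be the complement of $\mathsf P\cup\mathsf R$, and let $X=\{v_i:i\in\mathsf Q\}^\perp$. Then $g=pqr$, where $p,q,r$ are the products over $\mathsf P$, $\mathsf Q$ and $\mathsf R\setminus\mathsf P$. If $X$ contains a basic set $L$, then $q\in G_{L^\perp}$. So there is a small set $Y_k$ such that for $g\notin Y_k$ and all $s,t$, the set $X$ contains no basic set, that is, $G_X=\Z^X$.

For $g\notin Y_k$, let $m_X$ be the uniform measure on $\{1,\dots,k\}^X\subset G_X$. Let $\mathsf B$ be the set of minimal elements of the complement of $\mathsf P$. Their types are pairwise adjacent. Define the convolution product
\[
\mu_{t,s}(g)=\delta_p\ast\Big(\prod_{i\in\mathsf B}\nu_{v_i}(x_i)\Big)\ast m_X,
\]
and let $\mu(g)$ be its average over $t$ and $s$. On $Y_k$, define $\mu$ arbitrarily.

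Adding a trivial syllable at either end of the word does not change $\mu_{t,s}(g)$. Indeed, a trivial first syllable lies in $\mathsf P$. A trivial last syllable lies in $\mathsf R$, and it is not in $\mathsf B$, because it belongs to $\mathsf P$ as soon as all positions below it do. Now let $a$ be a generator of $G_v$, and write $1_v$ for the corresponding basis vector of $\Z^V$.

Suppose $g,ag\notin Y_k$. Allowing a trivial first syllable, we write $g=x_1\cdots x_n$ and $ag=(ax_1)x_2\cdots x_n$ with $x_1\in G_v$. Put $t'=t+(|ax_1|-|x_1|)1_v$, and compare $(g,t,s)$ with $(ag,t',s)$. The number $d_v(i)$ changes by $t'_v-t_v$ if $i\succeq1$, and is zero for both words otherwise. So $\mathsf P$ and $\mathsf B$ are unchanged. Except for at most one value of $s_v$, so are $\mathsf R$ and $X$. If $1\in\mathsf P$, then $\mu_{t',s}(ag)=a\mu_{t,s}(g)$. Otherwise $1\in\mathsf B$, $|x_1|>k$, and $G_v$ commutes with $p$, so these two measures differ by at most $\eta(k)$. At most one value of $t_v$ takes $t'$ out of range. Hence
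\[
\|\mu(ag)-a\mu(g)\|_1\le 4/k+\eta(k).
\]

Suppose $g,ga\notin Y_k$. We write $g=x_1\cdots x_n$ and $ga=x_1\cdots x_{n-1}(x_na)$ with $x_n\in G_v$, put $s'=s+(|x_na|-|x_n|)1_v$, and compare $(g,t,s)$ with $(ga,t,s')$. By symmetry, $\mathsf P,\mathsf B,\mathsf R$ and $X$ are unchanged except for at most one value of $t_v$. If $n\notin\mathsf P\cup\mathsf B$, the two measures are equal. If $n\in\mathsf P$, then all positions outside $\mathsf P$ are incomparable with $n$. So $v\in X$, and $a$ commutes with the factors indexed by $\mathsf B$. The measures then differ by at most $\|am_X-m_X\|_1=2/k$. If $n\in\mathsf B$, they differ by at most $\eta(|x_n|)$. This last case forces $d_v(n)-|x_n|\le t_v<d_v(n)$, which holds for at most $|x_n|$ values of $t_v$. Considering separately $|x_n|\le\sqrt k$ and $|x_n|>\sqrt k$, we get
\[
\|\mu(ga)-\mu(g)\|_1\le 6/k+2/\sqrt k+\eta(\sqrt k).
\]
Both bounds tend to $0$ as $k\to\infty$.
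\end{proof}

Let $\mathbb G$ be the torus of characters of $G$ that are trivial on the non-cyclic vertex groups. Conjugating by $\chi\in\mathbb G$, viewed as a multiplication operator, sends $\lambda(g)\rho(h)$ to $\chi(gh^{-1})\lambda(g)\rho(h)$. This defines a point-norm continuous action of $\mathbb G$ on $D$. It fixes every $e_S$, and so descends to each $Q_S$.

\begin{lem}\label{lem: quotient}
For $S\in\cS$ there is an isomorphism $Q_S\cong C(\T^{Z(S)})\otimes B_S\otimes B_S$. It sends $\lambda(a)\rho(b)e_S$ to $1\otimes a\otimes b$ for $a,b\in G_{S_0}$, and sends $\lambda(z)e_S=\rho(z^{-1})e_S$ to $z\otimes1\otimes1$ for $z\in G_{Z(S)}$. The only $\mathbb G$-invariant ideals of $Q_S$ are $0$ and $Q_S$.
\end{lem}

\begin{proof}
By Lemma \ref{lem: corner}, the representation $\kappa(a,b)=\lambda(a)\rho(b)e_S$ of $G_S\times G_S$ generates $Q_S$. Fix $x\in\mathbb C[G_S\times G_S]$ and $\varepsilon>0$. Apply Lemma \ref{lem: biexact} to the graph product $G_S$, obtaining $\mu$ and $Y\subset G_S$ with $\|\mu(agb^{-1})-a\mu(g)\|_1<\varepsilon$ for $g\notin Y$ and $(a,b)$ in the support of $x$. If $L\subset S$ is basic, then $S\cap L^\perp$ is a member of $\cS$ properly contained in $S$. Hence $1_Y\in e_SI^Se_S$.

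Define an isometry $W:\ell^2G_S\to\ell^2G_S\otimes\ell^2G_S$ by $W\delta_g=\sqrt{\mu(g)}\otimes\delta_g$. The representation $\tilde\kappa(a,b)=\lambda(a)\otimes\lambda(a)\rho(b)$ comes from a free action of $G_S\times G_S$, so it is regular. Moreover
\[
W^\ast\tilde\kappa(a,b)W\delta_g=\big\langle\sqrt{a\mu(g)},\sqrt{\mu(agb^{-1})}\big\rangle\,\kappa(a,b)\delta_g,
\]
and the scalar is within $\varepsilon$ of $1$ for the above $a,b,g$. Thus
\[
\|\kappa(x)(e_S-1_Y)\|\le\|x\|_{\Cr(G_S\times G_S)}+\varepsilon\|x\|_{\ell^1}.
\]
It follows that $Q_S$ is a quotient of $\Cr(G_S\times G_S)=C(\T^{Z(S)}\times\T^{Z(S)})\otimes B_S\otimes B_S$.

As $B_S\otimes B_S$ is simple, this quotient is the restriction to a closed subset of $\T^{Z(S)}\times\T^{Z(S)}$. The subset is non-empty by Lemma \ref{lem: averaging}, and it is $\mathbb G$-invariant. Since $\kappa(z,z)=e_S$ for $z\in G_{Z(S)}$, it is contained in $\{(\omega,\bar\omega):\omega\in\T^{Z(S)}\}$. The action of $\mathbb G$ on this torus is transitive, which gives all the assertions.
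\end{proof}

The next lemma describes the ideals $I_S$ without reference to the group.

\begin{lem}\label{lem: ideals}
Every ideal of $D$ generated by a projection is a sum of ideals $I_S$, $S\in\cS$. Moreover, if $I_S\subset I_{T_1}+\dots+I_{T_m}$, then $S\subset T_j$ for some $j$.
\end{lem}

\begin{proof}
The second assertion holds because $e_S\notin I^S$. For the first, let $I$ be generated by a projection. Since $\mathbb G$ is connected and homotopic projections are equivalent, $I$ is $\mathbb G$-invariant. It suffices to show that every irreducible representation $\pi$ of $D$ with $\pi(I)\ne0$ satisfies $\pi(e_S)\ne0$ for some $S\in\cS$ with $e_S\in I$.

Choose $S\in\cS$ minimal with $\pi(e_S)\neq0$; this is possible as $e_V=1$. If $T\in\cS$ and $T\not\supset S$, Lemma \ref{lem: corner} gives $\pi(e_SDe_T)=0$, so $\pi(e_T)=0$ by irreducibility. Thus $\pi(I^S)=0$. On the other hand $\pi(I)$ is irreducible, so $\pi(e_SIe_S)\neq0$. The image of $e_SIe_S$ in $Q_S$ is therefore a non-zero invariant ideal. By Lemma \ref{lem: quotient} we get $e_S\in I+I^S$, and by Lemma \ref{lem: averaging} we get $e_S\in I$.
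\end{proof}

From here on, $G'$ is a second graph product of non-trivial torsion-free hyperbolic groups over a finite graph $\Gamma'$, and its data are marked with primes. Until the end of Lemma \ref{lem: commute}, we assume that $V$ and $V'$ are centerless and that $\Cr(G)\cong\Cr(G')$. The isomorphism preserves the unique trace, so it is implemented by a unitary $\ell^2G\to\ell^2G'$ that intertwines the canonical conjugations $J$. We use it to identify the two Hilbert spaces. Then
\[
A:=\Cr(G)=\Cr(G'),\qquad M:=L(G)=L(G'),\qquad D=C^\ast(A,JAJ)=D'.
\]

\begin{col}\label{col: match}
There is an order isomorphism $\cS\ni S\mapsto S'\in\cS'$ such that $I_S=I'_{S'}$ and $I^S=(I')^{S'}$.
\end{col}

\begin{proof}
By Lemma \ref{lem: ideals}, the sums of the $I_S$ are the same ideals as the sums of the $I'_T$, $T\in\cS'$. Among these, the $I_S$ are exactly the non-zero ones that are not sums of strictly smaller ones, and $I_S\subset I_T$ if and only if $S\subset T$. The same holds for $G'$.
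\end{proof}

The algebras $Q_S$ and $Q'_{S'}$ are both full corners of $(I_S+I^S)/I^S$, so they are Morita equivalent. We now separate the left tensor factor from the right one.

\begin{lem}\label{lem: stable}
For every $S\in\cS$, the algebras $\Cr(G_S)$ and $\Cr(G'_{S'})$ are stably isomorphic.
\end{lem}

\begin{proof}
The primitive ideal spaces of $Q_S$ and $Q'_{S'}$ are homeomorphic, so $|Z(S)|=|Z(S')|$. By \eqref{eq: center}, it remains to show that $B=B_S$ and $B'=B'_{S'}$ are stably isomorphic.

Choose an irreducible representation $\sigma$ of $B$ on a Hilbert space $H$, necessarily separable. By Lemma \ref{lem: quotient}, $\mathrm{ev}_1\otimes\sigma\otimes\sigma$ is an irreducible representation of $e_SDe_S$. It is the corner of an irreducible representation $\pi$ of $D$, and $\pi(I^S)=0$ because $\pi(e_SI^Se_S)=0$. Put
\[
R=\pi(JAJ)'',\qquad \mathcal E=C^\ast(\pi(A),R),\qquad f=\pi(e_S),\qquad f'=\pi(e'_{S'}).
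\]
By Corollary \ref{col: match}, $f$ and $f'$ generate the same ideal of $\mathcal E$.

Let $R_0=\pi(\rho(G_S))''f$. Given $g\in G$, Lemma \ref{lem: corner} provides $a,c\in G_S$ such that $f\pi(\lambda(g)\rho(h))f\in\pi(\lambda(ac))R_0$ for all $h\in G$. Taking weak limits gives $f\pi(\lambda(g))Rf\subset\pi(\lambda(ac))R_0$. Since $R$ commutes with $\pi(A)$, we conclude that $f\mathcal Ef$ is generated by $\pi(\lambda(G_S))f$ and $R_0$. That is,
\[
f\mathcal Ef=\sigma(B)\otimes\mathbb B(H).
\]

The same reasoning applies to $G'$, since $\pi$ vanishes on $(I')^{S'}$. The algebra $Q'_{S'}$ acts irreducibly on the range of $f'$, so its center acts by scalars, and we obtain a representation $\pi'$ of $B'\otimes B'$. Then $f'\mathcal Ef'$ is generated by $\pi'(B'\otimes1)$ and $R_1=\pi'(1\otimes B')''$. As $B'$ is exact, the natural map $B'\odot (B')^{\ast\ast}\to(B'\otimes B')^{\ast\ast}$ is continuous for the minimal norm \cite[Proposition 9.2.7]{BO}. So $f'\mathcal Ef'$ is a quotient of $B'\otimes R_1$. By Kirchberg's slice lemma \cite[Lemma 4.1.9]{Ror}, a non-zero ideal of $B'\otimes R_1$ contains a non-zero elementary tensor. As $B'$ is simple and $R_1$ is a von Neumann algebra, it then contains $1\otimes p$ for some non-zero projection $p\in R_1$. In particular,
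\[
f'\mathcal Ef'\cong B'\otimes R_1.
\]

Let $\mathcal I$ be the ideal of $\mathcal E$ generated by $\sigma(B)\otimes\mathbb K(H)$, so that $f\mathcal If=\sigma(B)\otimes\mathbb K(H)$. The ideal $f'\mathcal If'$ of $B'\otimes R_1$ is non-zero, because $f$ lies in the ideal generated by $f'$. Conversely, $f'$ is equivalent to a subprojection of $f\otimes1_n$ for some $n$. So $f'\mathcal If'$ is isomorphic to a hereditary subalgebra of $M_n(B\otimes\mathbb K(H))$, and in particular is separable. It contains $B'\otimes pR_1p$ for some non-zero projection $p$. A norm-separable von Neumann algebra is finite dimensional, so we may take $p$ minimal. Then $B'\cong B'\otimes p$ is a hereditary subalgebra of the simple separable algebra $M_n(B\otimes\mathbb K(H))$. By Brown's theorem \cite{Bro}, $B'$ and $B$ are stably isomorphic.
\end{proof}

The poset $\cS$ does not record which subgroups commute. For that we pass to $M$. Let $P\subset pMp$ and $Q\subset qMq$ be von Neumann subalgebras. One writes $P\prec Q$ if $pL^2(M)q$ contains a non-zero $P$-$Q$ subbimodule that is finitely generated over $Q$. One writes $P\prec^sQ$ if $Pp_0\prec Q$ for every non-zero projection $p_0\in P'\cap pMp$. We need the following known facts.

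\begin{thm}\label{thm: intertwining}
\,
\begin{enumerate}
\item \textup{(\cite[Theorem 2.1 and Corollary 2.3]{Popa})} We have $P\not\prec Q$ if and only if there are unitaries $u_n\in P$ with $\|E_Q(qau_nbq)\|_2\to0$ for all $a,b\in M$.
\item \textup{(\cite[Lemma 3.5]{Vaes})} If $P\prec Q$, then $Q'\cap qMq\prec P'\cap pMp$.
\item \textup{(\cite[Lemma 2.4]{DHI})} If $P\prec Q$ and $Q\prec^sR$, then $P\prec R$.
\item \textup{(\cite[Lemma 2.4]{DHI})} If $Pz\prec Q$ for every non-zero projection $z\in pMp$ commuting with the normalizer of $P$ in $pMp$, then $P\prec^sQ$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem: commute}
For $S,T\in\cS$, the groups $G_S$ and $G_T$ commute if and only if $G'_{S'}$ and $G'_{T'}$ commute.
\end{lem}

\begin{proof}
Write $M_U=L(G_U)$ for $U\subset V$, and $N_U=L(G'_U)$ for $U\subset V'$. We first note that
\begin{equation}\label{eq: commutant}
(M_U)'\cap M=M_{C(U)},
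\end{equation}
and likewise for $G'$. Indeed, suppose $g$ has a finite $G_U$-conjugacy class, and let $v\in U$. Then $g$ commutes with a finite index subgroup of $G_v$. By Lemma \ref{lem: cosets}, $g\in G_v\times G_{\lk(v)}$, and its first coordinate is trivial unless $G_v$ is cyclic. Hence $g\in G_{C(U)}$, which gives \eqref{eq: commutant}. In particular, the center of $M_U$ is $M_{Z(U)}$. For $S\in\cS$ the set $S^\perp$ is centerless, so $M_S$ and $M_{C(S)}$ have the same center.

\emph{Step 1: $M_S\prec^sN_{S'}$ and $N_{S'}\prec^sM_S$.} By symmetry it is enough to prove the first. Suppose $M_Sp\not\prec N_{S'}$ for a non-zero projection $p\in(M_S)'\cap M$. Then there are unitaries $u_n\in M_S$ with $\|E_{N_{S'}}(au_npb)\|_2\to0$ for all $a,b\in M$. So the vectors $\xi_n=u_np\in L^2(M)$ satisfy $x\xi_n\to0$ for every $x\in I'_{S'}=I_S$. But $\|e_S\xi_n\|=\|E_{M_S}(p)\|_2$ is a non-zero constant.

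\emph{Step 2: $N_{S'}\prec M_Sq$ for every non-zero central projection $q\in M_S$.} Suppose not. Since $M_S=M_Sq\oplus M_S(1-q)$, Step 1 gives $N_{S'}\prec^sM_S(1-q)$. It also gives $M_Sq\prec N_{S'}$, so $M_Sq\prec M_S(1-q)$ by Theorem \ref{thm: intertwining}(3). We contradict this by showing that
\[
\|E_{M_S}(a\lambda(g_S^n)qb)(1-q)\|_2\to0\qquad\text{for all }a,b\in M.
\]
We may take $a=\lambda(g)$ and $b=\lambda(h^{-1})$. Apply Lemma \ref{lem: corner} to $e_S\lambda(g)\rho(h)e_S$. If $U=S$, this operator preserves $L^2(M_S)q$, so the expression vanishes. If $U\neq S$, it is bounded by $\|1_Y\lambda(g_S^n)q\|_2$ for a fixed two-sided translate $Y$ of $G_U$, and this tends to $0$ by \eqref{eq: escape}.

\emph{Step 3: conclusion.} By Step 2, \eqref{eq: commutant} and Theorem \ref{thm: intertwining}(2), we have $M_{C(S)}q\prec N_{C(S')}$ for every non-zero central projection $q$ of $M_{C(S)}$. The normalizer of $M_{C(S)}$ contains the unitaries of $M_S$ and of $M_{C(S)}$, so any projection commuting with it is central in $M_{C(S)}$. Thus $M_{C(S)}\prec^sN_{C(S')}$ by Theorem \ref{thm: intertwining}(4).

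Now suppose $G_S$ and $G_T$ commute. Then $N_{T'}\prec M_T\subset M_{C(S)}$, and hence $N_{T'}\prec N_{C(S')}$. This forces $T'\subset C(S')$, since otherwise the powers of $g_{T'}$ would satisfy the condition in Theorem \ref{thm: intertwining}(1), by \eqref{eq: escape}. So $G'_{S'}$ and $G'_{T'}$ commute. The converse is symmetric.
\end{proof}

We now drop the assumption that $V$ and $V'$ are centerless.

\begin{thm}\label{thm: main}
Let $G$ and $G'$ be graph products of non-trivial torsion-free hyperbolic groups over finite graphs, and suppose $\Cr(G)\cong\Cr(G')$. Then there is an order isomorphism $\cS\ni S\mapsto S'\in\cS'$ such that, for all $S,T\in\cS$:
\begin{enumerate}
\item $\Cr(G_S)$ and $\Cr(G'_{S'})$ are stably isomorphic;
\item $G_S$ and $G_T$ commute if and only if $G'_{S'}$ and $G'_{T'}$ commute.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq: center}, the center of $\Cr(G)$ is $C(\T^{Z(V)})$, and each of its simple quotients is $\Cr(G_{V_0})$. Hence $|Z(V)|=|Z(V')|$ and $\Cr(G_{V_0})\cong\Cr(G'_{V'_0})$. Corollary \ref{col: match} and Lemmas \ref{lem: stable} and \ref{lem: commute} prove the theorem for $G_{V_0}$ and $G'_{V'_0}$. Every centerless set lies in $V_0$, so the members of $\cS$ are obtained by adjoining $Z(V)$ to the members of the corresponding family for $G_{V_0}$. This tensors each algebra with $C(\T^{Z(V)})$ and does not affect commutation.
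\end{proof}

When the single vertices belong to $\cS$, we recover the vertex algebras.

\begin{col}\label{col: vertex}
Suppose that all vertex groups of $G$ and $G'$ are non-cyclic, and that in both graphs no two distinct vertices satisfy $\lk(v)\subset\lk(w)$. If $\Cr(G)\cong\Cr(G')$, then there is a graph isomorphism $v\mapsto v'$ such that $\Cr(G_v)$ and $\Cr(G'_{v'})$ are stably isomorphic for every $v$. This applies in particular to direct products.
\end{col}

\begin{proof}
Every set of vertices is centerless, so $\cS$ contains $\emptyset=V^\perp$ and each $\{v\}=\lk(v)^\perp$. The single vertices are thus the atoms of $\cS$, and likewise of $\cS'$. Now apply Theorem \ref{thm: main}.
\end{proof}

For right-angled Artin groups we can also count the vertices that $\cS$ does not separate. Such a group has the Haagerup property, so it satisfies the Baum--Connes conjecture \cite{HK}. Its Salvetti complex is a classifying space with one $k$-cell for each clique of $k$ vertices, and with zero cellular differentials \cite{Cha}. By the Chern character,
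\begin{equation}\label{eq: K}
\operatorname{rank}K_i(\Cr(G_S))=\#\{\text{cliques }K\subset S: |K|\equiv i \bmod 2\},
\end{equation}
where the empty clique is counted.

\begin{col}\label{col: raag}
Let $G$ and $G'$ be the right-angled Artin groups of finite graphs $\Gamma$ and $\Gamma'$. Suppose that no two distinct vertices of $\Gamma$ satisfy $\st(v)\subset\st(w)$. Then $\Cr(G)\cong\Cr(G')$ if and only if $\Gamma\cong\Gamma'$.

In particular, two graph products of non-abelian free groups of finite rank, over arbitrary finite graphs, have isomorphic reduced $C^\ast$-algebras if and only if they are isomorphic groups.
\end{col}

\begin{proof}
For a vertex $v$ of either graph, let $S(v)$ be the smallest member of $\cS$ (or of $\cS'$) containing $v$. Since $v\in L^\perp$ means $L\subset\lk(v)$, we have $S(v)=(\lk(v)_0)^\perp$. Hence
\[
S(v)\cap\lk(v)=Z(\lk(v))=\{w\neq v:\st(v)\subset\st(w)\}.
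\]
Call $v$ \emph{good} if this set is empty. In that case $S(v)=\lk(v)^\perp$. By hypothesis, every vertex of $\Gamma$ is good.

Two distinct good vertices $v,w$ are adjacent if and only if $G_{S(v)}$ and $G_{S(w)}$ commute. Indeed, if $w\in\lk(v)$, then $S(v)\subset\lk(w)$, and every vertex of $\lk(w)$ is adjacent to all of $S(w)$. The converse is clear.

Suppose $\Cr(G)\cong\Cr(G')$, and let $S\mapsto S'$ be as in Theorem \ref{thm: main}. Put $W_S=\{v:S(v)=S\}$, so that $S$ is the disjoint union of the $W_T$ with $T\in\cS$, $T\subset S$. Define $W_{S'}$ likewise. We show by induction on $S$ that $|W_S|=|W_{S'}|$ and that all vertices of $W_{S'}$ are good.

Assume this for all $T\subsetneq S$. By the previous observation and Theorem \ref{thm: main}(2), any bijections $W_T\to W_{T'}$ combine to an isomorphism between the graphs induced on $S\setminus W_S$ and $S'\setminus W_{S'}$. The vertices of $W_S$ have no neighbors in $S$, so $S$ and $S\setminus W_S$ have the same even cliques. By Theorem \ref{thm: main}(1) and \eqref{eq: K}, the sets $S'$ and $S'\setminus W_{S'}$ then have the same number of even cliques. So no edge in $S'$ has an endpoint in $W_{S'}$, which says that these vertices are good. Comparing the numbers of odd cliques now gives $|W_S|=|W_{S'}|$, and the induction is complete. The bijections $W_S\to W_{S'}$, $S\in\cS$, therefore form an isomorphism $\Gamma\to\Gamma'$. The converse implication is trivial.

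Finally, a graph product of non-abelian free groups of finite rank is the right-angled Artin group of a graph in which each vertex $w$ has the same link as some other vertex $\tilde w$. If $v$ is adjacent to $w$, then $\tilde w\in\st(v)\setminus\st(w)$. So the hypothesis on stars holds.
\end{proof}

\end{document}
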